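\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ep}{\varepsilon}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Uniform regularity in the high friction limit for the compressible Euler system with a physical vacuum boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

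\begin{abstract}
We justify the porous medium equation, together with its free boundary, as the high friction limit of the damped compressible Euler system with a physical vacuum. The result holds in every dimension and for every adiabatic exponent $\gamma>1$, for large densities without symmetry and for ill-prepared velocities. Smooth solutions exist, with bounds independent of the friction, on any compact time interval on which the limit solution is regular, and the vacuum boundary converges at the optimal rate. If the limit solution is regular for all times, as it is when the square root of the initial enthalpy is concave, then for large friction the Euler solution is global and approaches the Barenblatt solution. The data need not be close to the Barenblatt profile.
\end{abstract}

\maketitle

\noindent\textbf{Keywords:} uniform regularity, high friction limit, physical vacuum, porous medium equation

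\tableofcontents

\section{Introduction}

This paper concerns the isentropic Euler system with strong friction in the diffusive scaling:
\begin{equation}\label{euler}
\left\{\begin{aligned}
&\partial_t\rho+\div(\rho u)=0,\\
&\ep^2\big(\partial_t(\rho u)+\div(\rho u\otimes u)\big)+\na p(\rho)=-\rho u,\qquad p(\rho)=\tfrac{\gamma-1}{\gamma}\rho^\gamma .
\end{aligned}\right.
\end{equation}
Here $x\in\R^d$, $d\ge1$, $\gamma>1$ and $\ep\in(0,1]$. One obtains \eqref{euler} from the Euler system with friction coefficient $1/\ep$ by taking $\ep t$ as the new time and dividing the velocity by $\ep$.

The gas fills a bounded domain which moves with the flow and is surrounded by vacuum. Put
\[
\kappa=\gamma-1,\qquad \alpha=1/\kappa,\qquad q=\rho^{\kappa},\qquad D_t=\partial_t+u\cdot\na .
\]
In terms of the enthalpy $q$, the system reads
\begin{equation}\label{sys}
D_tq+\kappa q\div u=0,\qquad \ep^2D_tu+u+\na q=0\qquad\text{in }\{q>0\}.
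\end{equation}
We impose the physical vacuum condition: $q=0$ and $\na q\neq0$ on the boundary. Setting $\ep=0$ gives Darcy's law $u=-\na q$. The limit enthalpy $b$ and the limit density $n=b_+^\alpha$ should therefore solve the porous medium equation
\begin{equation}\label{pme}
\partial_tb=\kappa b\Delta b+|\na b|^2\quad\text{in }\{b>0\},\qquad\text{that is,}\qquad \partial_tn=\Delta p(n)\quad\text{in }\R^d .
\end{equation}

We first recall what is known about this limit. Marcati and Milani \cite{MM} proved it for one-dimensional entropy solutions, a framework which gives no control of the vacuum boundary. Smooth solutions near a positive constant density were treated by Coulombel and Goudon \cite{CG}, Lin and Coulombel \cite{LC}, and Crin-Barat and Danchin \cite{CD}. Lattanzio and Tzavaras \cite{LT} used the relative entropy when the limit density is bounded below.

The physical vacuum condition was singled out by T.-P.~Liu \cite{Liu}, who was comparing \eqref{euler} with the Barenblatt solution of \eqref{pme}. The local theory without friction is due to Coutand and Shkoller \cite{CS}, Jang and Masmoudi \cite{JM}, and Ifrim and Tataru \cite{IT}. It works on the acoustic time scale, which is $O(\ep)$ in our variables. With a fixed friction, global smooth solutions were constructed by Luo and Zeng \cite{LZ} in one dimension, and by Zeng in the radial case \cite{Z1} and in several dimensions \cite{Z2}. These three works concern small perturbations of the Barenblatt solution. For large one-dimensional entropy solutions, Huang, Marcati and Pan \cite{HMP} proved convergence to the Barenblatt solution in Lebesgue norms.

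To our knowledge, two questions have remained open. Do smooth physical vacuum solutions of \eqref{sys} survive on a time interval independent of $\ep$, with a boundary converging to the interface of \eqref{pme}? And, apart from the solutions with quadratic $q$, are there global smooth solutions that start far from the Barenblatt profile? We answer both affirmatively.

The physical velocity is $\ep u$, so that $\ep\to0$ is a low Mach number limit in which the coefficients of the acoustic operator vary by an amount of order one. A similar situation was studied by Sun \cite{Sun} for the Navier--Stokes system with large temperature variations in a fixed domain, and our a priori estimate shares the general strategy of that paper.

\subsection{Weighted Sobolev spaces and notations}

A \emph{profile} is a function $q\in C^\infty(\overline{\Omega_q})$, where $\Omega_q$ is a bounded, connected, smooth open set, such that $q>0$ in $\Omega_q$ while $q=0$ and $\na q\ne0$ on $\partial\Omega_q$. A solution of \eqref{sys} is \emph{regular} if each $q(t)$ is a profile, $(q,u)$ is smooth up to the boundary in $(t,x)$, and the flow of $u$ maps $\overline{\Omega_{q(0)}}$ diffeomorphically onto $\overline{\Omega_{q(t)}}$. Regular solutions of \eqref{pme} are defined in the same way, with the velocity $-\na b$. Every profile launches a regular solution of \eqref{pme} on some interval $[0,T]$; see \cite{DH,Koch}.

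For $j\in\mathbb N$ and $\mu>-1$ we set
\[
\|f\|_{j,\mu}^2=\sum_{i\le j}\int_{\Omega_q}q^{\mu+j}|\na^if|^2\,dx .
\]
This is the scale used in \cite{IT}. For a scalar $s$ and a vector field $w$ we abbreviate
\[
\|s\|_j=\|s\|_{j,\alpha-1},\qquad \|w\|_j=\|w\|_{j,\alpha},\qquad \|\curl w\|_j=\|\curl w\|_{j,\alpha+1},
\]
where $(\curl w)_{il}=\partial_iw_l-\partial_lw_i$. The quantities to be estimated are
\[
\cN_k=\|q\|_k+\ep\|u\|_k\qquad\text{and the defect in Darcy's law,}\qquad z=u+\na q .
\]
We fix the integers $r=3d+\lceil\alpha\rceil+1$ and $k_0=2r+8$, which we have not tried to minimize.

Let $b$ be a regular solution of \eqref{pme} on $[0,T]$. We extend it smoothly to $[0,T]\times\R^d$, so that it is negative outside $\overline{\Omega_{b(t)}}$ and equals $-1$ for large $|x|$. A profile $q$ is called \emph{admissible} (at time $t$) if
\begin{equation}\label{adm}
\|q-b(t)\|_{C^2(\overline{\Omega_q})}\le\delta_0 .
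\end{equation}
The small constant $\delta_0=\delta_0(b)$ is fixed in the appendix.

\subsection{Main results}

We write $d_H$ for the Hausdorff distance.

\begin{thm}[Uniform estimates and convergence]\label{thm1}
Let $b$ be a regular solution of \eqref{pme} on $[0,T]$, let $m\ge k_0+1$ and $M>0$. There exist $\ep_0,C>0$ with the following property. Let $\ep\le\ep_0$, $q_0=b(0)$, and let $u_0\in C^\infty(\overline{\Omega_{q_0}})$ satisfy $\ep\|u_0\|_m\le M$. Then \eqref{sys} has a unique regular solution on $[0,T]$ with data $(q_0,u_0)$, and
\begin{equation}\label{unif}
\sup_{[0,T]}\cN_m+\int_0^T\|u\|_m^2\,dt\le C .
\end{equation}
With $\eta=\ep^2(1+\|u_0+\na q_0\|_{m-2})$, which is at most $C\ep$, we have
\begin{equation}\label{rate}
\sup_{[0,T]}\Big(\|q-b\|_{L^\infty(\Omega_q)}+d_H(\partial\Omega_{q},\partial\Omega_{b})\Big)+\int_0^T\|u+\na q\|_{C^1(\overline{\Omega_q})}\,dt\le C\eta .
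\end{equation}
Moreover $\sup_{[0,T]}\|q-b\|_{m-1}\to0$ as $\ep\to0$, uniformly with respect to $u_0$.
\end{thm}

\begin{rmk}
The data are ill-prepared: the physical velocity $\ep u_0$ may be of order one, and it may be rotational. The rate in \eqref{rate} is $\ep$ in this case, and $\ep^2$ if $u_0$ is bounded. Both rates are optimal. Indeed, let $c\in\R^d$ and $\xi(t)=\ep^2(1-e^{-t/\ep^2})c$. If $(q,u)$ solves \eqref{sys}, then so does $(q(t,x-\xi),\,u(t,x-\xi)+\xi')$. The two solutions have the same initial density, and their boundaries are at distance $|\xi(t)|$.
\end{rmk}

To describe large times, let $\beta=1/(2+d\kappa)$ and
\begin{equation}\label{scale}
q_\lambda(t,x)=\lambda^{1-2\beta}q(\lambda t,\lambda^\beta x),\qquad u_\lambda(t,x)=\lambda^{1-\beta}u(\lambda t,\lambda^\beta x).
\end{equation}
This scaling preserves the mass, and it turns \eqref{sys} into the same system with $\ep^2$ replaced by $\ep^2/\lambda$. It leaves invariant the Barenblatt solution $b^*(t,x)=c_*t^{2\beta-1}-\beta|x|^2/(2t)$. We choose $c_*$ so that $n^*=(b^*)_+^\alpha$ has the same mass as $n$.

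\begin{thm}[Global existence for large data]\label{thm2}
Let $b$ be a regular solution of \eqref{pme} on $[0,\infty)$, let $m\ge k_0+1$ and $M>0$. There exist $\ep_0,C>0$ such that, for $\ep\le\ep_0$ and data as in Theorem \ref{thm1}, the regular solution of \eqref{sys} is global and
\begin{equation}\label{glob}
\sup_{\lambda\ge1}\|q_\lambda(1)\|_{m-1}\le C,\qquad \sup_{t\ge0}\|\rho(t)-n(t)\|_{L^1(\R^d)}\le C\eta .
\end{equation}
For each such solution,
\begin{equation}\label{asym}
\|q_\lambda(1)-b^*(1)\|_{C^2}+\|u_\lambda(1)-\beta x\|_{C^1}\longrightarrow0\qquad\text{as }\lambda\to\infty,
\end{equation}
the norms being taken on $\overline{\Omega_{q_\lambda(1)}}$. In particular $t^{-\beta}\partial\Omega_{q(t)}$ converges to the sphere $\partial\Omega_{b^*(1)}$.
\end{thm}

Daskalopoulos, Hamilton and Lee \cite{DHL} proved that if $q_0$ is a profile and $\sqrt{q_0}$ is concave, then the solution of \eqref{pme} is regular for all times. Hence:

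\begin{cor}\label{cor}
Let $q_0$ be a profile on a convex domain with $\sqrt{q_0}$ concave, and let $v_0\in C^\infty(\overline{\Omega_{q_0}})$ be arbitrary. For all small $\ep$, the data $(q_0,v_0/\ep)$ launch a global regular solution of \eqref{sys}, and it satisfies \eqref{glob} and \eqref{asym}.
\end{cor}

\begin{rmk}
Equivalently, when the friction coefficient equals one, the data $(q_0(\delta x),v_0(\delta x))$ launch a global regular solution for all small $\delta$. The domain may be arbitrarily eccentric. We claim nothing beyond the first singular time of $b$, such as the time at which a hole closes.
\end{rmk}

Both theorems come from the following a priori estimate. Its essential feature is that $C_1$ does not depend on the decay rate $\Lambda$, and that neither $C_1$ nor $K$ depends on $R$.

\begin{prop}\label{apriori}
Let $b$ be a regular solution of \eqref{pme} on $[0,T]$, let $k\ge k_0$ and $A\ge1$. There is $C_1\ge1$ such that for every $\Lambda>0$ there is $K>0$, and then for every $R\ge1$ there are $\ep_*,C>0$, for which the following holds. Let $\ep\le\ep_*$, and let $(q,u)$ be a regular solution of \eqref{sys} on $[0,T']\subset[0,T]$ such that at all times
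\begin{equation}\label{boot}
q\text{ is admissible},\qquad\|q\|_{k-1}\le A,\qquad\cN_k\le R .
\end{equation}
Then, with $\zeta=\|z\|_{k-2}$ and for $t\le T'$,
\begin{gather}
\cN_k(t)\le C_1e^{-\Lambda t}\cN_k(0)+K,\qquad\int_0^{T'}\|u\|_k^2\,dt\le C,\label{ap1}\\
\zeta(t)\le e^{-t/(2\ep^2)}\zeta(0)+C\ep,\qquad\int_0^{T'}\zeta\,dt\le C\ep^2(1+\zeta(0)).\label{ap2}
\end{gather}
\end{prop}

\subsection{Difficulties and strategies}

Away from vacuum, the commutators of spatial derivatives with the acoustic terms are absorbed by the friction. At a physical vacuum this fails. The commutator $\na q\cdot\na^ku$ has one factor $q$ fewer than the main term $q\na^k\div u$, and the dissipation does not control it in the required weight.

The scheme of \cite{Sun}, which builds on \cite{MS,Al,MRS}, avoids such commutators. Energy estimates are made on the derivatives $(\ep\partial_t)^k$. Spatial regularity of the compressible part is then recovered recursively from the equations, and the remaining part is controlled through a vorticity. Also, the velocity is corrected by the gradient of a scalar unknown, and a damped transport equation supplies further bounds. We keep the recursive recovery and the use of the vorticity, while our $z$ and its equation resemble the last two ingredients. There are three main differences.

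First, the friction makes true time derivatives very large in the initial layer. We keep only their acoustic part, that is, the iterates of the acoustic operator. Since the weight $q$ is also an unknown, the iteration starts from corrected second order unknowns, taken from \cite{IT}.

Second, the elliptic estimates must hold on a moving domain with a degenerate weight. Related bounds appear in \cite{IT}. We derive what we need from one Bochner type identity in Cartesian coordinates, valid at every order (Lemma \ref{divcurl}).

Third, an estimate that grows in time would not give Theorem \ref{thm2}. A cross term in the manner of Shizuta and Kawashima \cite{SK} makes the top order norm decay at any prescribed rate once $\ep$ is small. This decay beats the loss caused by \eqref{scale}, and we can iterate on dyadic time intervals, as in the renormalization method of \cite{BKL}. Our corrected velocity $z$ is the damped mode of \cite{CD}.

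\subsection{Sketch of the uniform estimates}\

$\bullet$ \textbf{Step 1. Acoustic unknowns.} We construct $Q_j,V_j$, which solve a damped skew-symmetric system, and we estimate the source terms (Section 2).

$\bullet$ \textbf{Step 2. Spatial derivatives.} We show that $Q_k$, $V_k$ and the vorticity control $\|q\|_k$ and $\|u\|_k$ (Section 3).

$\bullet$ \textbf{Step 3. Energy and Darcy defect.} We combine the energy inequality, the cross term and the damped equation for $z$ (Section 4).

\smallskip
\textbf{Organization of the paper.} Steps 1--3 prove Proposition \ref{apriori}. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 5 and 6. The appendix contains the weighted inequalities, and it does not depend on the other sections.

\smallskip
\textbf{Further notations.} We write $f*g$ for a bilinear expression with constant coefficients, $L^2(q^\mu)$ for $L^2(\Omega_q,q^\mu dx)$, and $f_\pm=\max(\pm f,0)$. We set $((\na u)^Tw)_i=\partial_iu_l\,w_l$. No constant depends on $\ep$ unless we say so.

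\section{Estimates for the acoustic unknowns}

In Sections 2--4 we fix $k\ge k_0$ and a regular solution of
\begin{equation}\label{sysnu}
D_tq+\kappa q\div u=0,\qquad\ep^2D_tu+\nu u+\na q=0,\qquad\nu\in\{0,1\},
\end{equation}
with $q$ admissible and $\|q\|_{k-1}\le A$. The case $\nu=0$ is needed only for the construction of solutions. Constants implicit in $\lesssim$ depend on $b,k,A$. We put
\[
B=1+\|q\|_k,\qquad a=\|u\|_{k-2}.
\]
By \eqref{A1} and \eqref{A3}, $\|\na u\|_{L^\infty}\lesssim a\lesssim\|u\|_k$. The first equation of \eqref{sysnu} gives, for $\mu>-1$,
\begin{equation}\label{transp}
\frac d{dt}\int_{\Omega_q}q^\mu F=\int_{\Omega_q}q^\mu\big(D_tF+(1-\kappa\mu)F\div u\big).
\end{equation}

For scalars $s,s'$ and vector fields $w,w'$, define the acoustic operator $\cS$ and the scalar products
\[
\cS s=\na s,\quad\cS w=\kappa q\div w+\na q\cdot w,\qquad
\la s,s'\ra=\alpha\int q^{\alpha-1}ss',\quad\la w,w'\ra=\int q^\alpha w\cdot w'.
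\]
We write $\la F\ra^2=\la F,F\ra$. Since $\alpha q^{\alpha-1}s\,\cS w+q^\alpha w\cdot\na s=\div(q^\alpha sw)$, we have
\begin{equation}\label{skew}
\la\cS F,G\ra=-\la F,\cS G\ra ,
\end{equation}
and no boundary condition is required. Let
\[
\cL w=\kappa\na(q\div w)+(\na w)^T\na q=\na\cS w-(\na^2q)w ,
\]
and define
\[
Q_2=\kappa q\Delta q+\tfrac12|\na q|^2,\qquad V_2=\cL u,\qquad Q_{j+1}=\cS Q_j,\qquad V_{j+1}=\cS V_j .
\]
Thus $Q_j$ depends only on $q$, and $V_j$ is linear in $u$. One of them is a scalar and the other is a vector field.

\begin{lem}
We have $D_t\na q=-V_2$ and, for $j\ge2$,
\begin{equation}\label{QV}
D_tQ_j+V_{j+1}=f_j,\qquad\ep^2D_tV_j+\nu V_j+Q_{j+1}=\ep^2g_j .
\end{equation}
The source terms are given by
\begin{gather*}
f_2=q\,\na u*\na^2q,\qquad g_2=\na u*q\na^2u+\na q*\na u*\na u,\\
f_{j+1}=\cS f_j+[D_t,\cS]Q_j,\qquad g_{j+1}=\cS g_j+[D_t,\cS]V_j,
\end{gather*}
where
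\begin{equation}\label{comm}
[D_t,\cS]s=-(\na u)^T\na s,\qquad[D_t,\cS]w=\na u*q\na w+(q\na^2u+\na q*\na u)*w .
\end{equation}
\end{lem}

\begin{proof}
We use $[D_t,\partial_i]=-\partial_iu_l\,\partial_l$. First, $D_t\na q=-\kappa\na(q\div u)-(\na u)^T\na q=-V_2$. This identity and $D_tq=-\kappa q\div u$ give \eqref{comm}. They also give
\[
D_tQ_2=-\kappa^2q\div u\,\Delta q-\kappa q\big(\div V_2+\na u:\na^2q\big)-\na q\cdot V_2=-\cS V_2+f_2 .
\]
Next, apply $\cL$ to the second equation of \eqref{sysnu} and note that $\cL\na q=\na Q_2$. We obtain the equation for $V_2$ with $g_2=[D_t,\cL]u$. This has the stated form, because $\cL u=q\na^2u+\na q*\na u$ schematically. The equations for $j\ge3$ follow by applying $\cS$ repeatedly.
\end{proof}

\begin{lem}\label{bounds}
For $0\le i\le k-3$ we have $\|\cS F\|_i\lesssim\|F\|_{i+1}$. For $2\le j\le l\le k$,
\[
\|Q_j\|_{l-j}\lesssim1+\|q\|_l,\qquad\|V_j\|_{l-j}\lesssim\|u\|_l .
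\]
\end{lem}

\begin{proof}
By \eqref{A1}, $\|\na q\|_{k-2,\alpha}+\|\na q\|_{k-3,\alpha-1}\lesssim1$. By \eqref{A4}, multiplication by $\na q$ is therefore bounded for $\|\cdot\|_{i,\alpha}$ if $i\le k-2$, and for $\|\cdot\|_{i,\alpha-1}$ if $i\le k-3$. Together with \eqref{A1} and \eqref{A5}, this proves the first claim. It also proves the case $j=2$, except for the term $|\na q|^2$ when $l=k$. For that term, \eqref{A4} gives the bound $\|\na q\|_{k-2,\alpha-1}\|\na q\|_{k-4,\alpha-1}\lesssim\|q\|_k$. The first claim then yields the cases $j\ge3$.
\end{proof}

\begin{lem}\label{sources}
For $2\le j\le k$,
\[
\|f_j\|_{k-j}\lesssim\|u\|_k+aB,\qquad\|g_j\|_{k-j}\lesssim a\big(\|u\|_k+aB\big).
\]
\end{lem}

\begin{proof}
At a fixed time, $f_j$ and $g_j$ are homogeneous in $u$, of degrees one and two. We may thus assume $a=1$. Say that $f\in\cB^i_\mu$ if
\[
\|f\|_{i,\mu}\lesssim B+\|u\|_k\qquad\text{and, when }i\ge2,\qquad\|f\|_{i-2,\mu}\lesssim1 .
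\]
By \eqref{A1}, \eqref{A5} and \eqref{A4}, these classes obey the rules
\begin{gather*}
\na\cB^{i+1}_\mu\subset\cB^i_{\mu+1},\qquad\cB^{i+1}_{\mu+1}\subset\cB^i_\mu\subset\cB^i_{\mu+1},\\
q\,\cB^i_{\mu+2}\subset\cB^i_\mu\quad(i\le k-1),\qquad\cB^i_\mu*\cB^l_\mu\subset\cB^i_\mu\quad(i\le l,\ l\ge k-3),
\end{gather*}
for the values of $\mu$ allowed in those inequalities. From $q\in\cB^k_{\alpha-1}$ and $u\in\cB^k_\alpha$ we obtain
\[
\na u,\ \na^2q\in\cB^{k-2}_{\alpha+1},\qquad\na q,\ \na u,\ q\na^2u\in\cB^{k-2}_\alpha\subset\cB^{k-3}_{\alpha-1}.
\]
Hence $f_2\in\cB^{k-2}_{\alpha-1}$ and $g_2\in\cB^{k-2}_\alpha$.

Now let $0\le i\le k-3$. If $s\in\cB^{i+1}_{\alpha-1}$, then $\na s\in\cB^i_\alpha$, so that $[D_t,\cS]s\in\cB^i_\alpha$. If $w\in\cB^{i+1}_\alpha$, then $q\na w$ and $w$ lie in $\cB^i_{\alpha-1}$, so that $[D_t,\cS]w\in\cB^i_{\alpha-1}$. By Lemma \ref{bounds}, this applies to $Q_j$ and $V_j$ with $i=k-j-1$. We conclude by induction on $j$, using the first claim of Lemma \ref{bounds} for $\cS f_j$ and $\cS g_j$.
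\end{proof}

\section{Recovery of the spatial derivatives}

Let $\omega=\curl u$. We define the dissipation and the energy by
\[
\cD_k=\la V_k\ra^2+\|\omega\|_{k-1}^2+\la u\ra^2,\qquad\cE_k=1+\la Q_k\ra^2+\ep^2\cD_k .
\]

\begin{prop}\label{coerc}
We have $\cD_k\approx\|u\|_k^2$ and $\cE_k\approx B^2+\ep^2\|u\|_k^2$.
\end{prop}

\begin{proof}
The upper bounds follow from Lemma \ref{bounds}. For the lower bounds we apply Lemma \ref{divcurl}, whose notation $\Gamma_I$ we use, in three ways.

\emph{From level $k$ to level $2$.} Let $|I|=i\le k-3$. The difference $\alpha\partial_I\cS w-\Gamma_I(w)$ is a sum of terms $\na^l(\na^2q)*\na^{i-1-l}w$. By \eqref{A4}, its norm in $L^2(q^{\alpha+i-1})$ is at most $C\|\na^2q\|_{k-4,\alpha}\|w\|_{i-1}\lesssim\|w\|_i$. Therefore
\[
\|w\|_{i+1}\lesssim\|\cS w\|_i+\|\curl w\|_i+\|w\|_i .
\]
For scalars, $\|s\|_{i+1}\lesssim\|\cS s\|_i+\|s\|_i$ by definition. The vector fields among the $Q_j,V_j$ are gradients, with the exception of $V_2=\na\cS u-(\na^2q)u$. For this one, $\curl V_2=\na^2q*\na u$, so $\|\curl V_2\|_{k-3}\lesssim\|u\|_{k-2}$ by \eqref{A4}. We apply these inequalities for $j=k-1,\dots,2$ with $i=k-j-1$, and we bound the lower order terms by Lemma \ref{bounds} with $l=k-1$. This gives
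\begin{equation}\label{down}
\|Q_2\|_{k-2}\lesssim\la Q_k\ra+1,\qquad\|V_2\|_{k-2}\lesssim\la V_k\ra+\|u\|_{k-1}.
\end{equation}

\emph{From $Q_2$ to $q$.} For $|I|=k-2$, the difference $\alpha\partial_IQ_2-\Gamma_I(\na q)$ is a sum of terms $\na^l(\na^2q)*\na^{k-4-l}(\na^2q)$. Its norm in $L^2(q^{\alpha+k-3})$ is at most $C\|\na^2q\|^2_{k-4,\alpha+1}\lesssim1$. Lemma \ref{divcurl}, applied to $w=\na q$, yields $\|q\|_k\lesssim\|Q_2\|_{k-2}+1$.

\emph{From $V_2$ to $u$.} For $I=(i,J)$ with $|J|=k-2$, the difference $\alpha\partial_J(V_2)_i-\Gamma_I(u)$ is a sum of terms $\na^l(\na^2q)*\na^{k-3-l}(\na u)$. Its norm in $L^2(q^{\alpha+k-2})$ is at most $C\|\na^2q\|_{k-3,\alpha+1}\|\na u\|_{k-3,\alpha+1}\lesssim\|u\|_{k-2}$. Hence
\[
\|u\|_k\lesssim\|V_2\|_{k-2}+\|\omega\|_{k-1}+\|u\|_{k-1}.
\]
We insert \eqref{down}, and we replace $\|u\|_{k-1}$ by $\la u\ra$ by means of \eqref{A2}.
\end{proof}

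\section{Uniform estimates -- proof of Proposition \ref{apriori}}

\begin{lem}\label{energy}
For $\nu\in\{0,1\}$,
\begin{equation}\label{en}
\tfrac12\cE_k'+\nu\cD_k\lesssim B\|u\|_k+a\,\cE_k+\ep^2a^2B\|u\|_k .
\end{equation}
If $\nu=1$, the cross term $\cC_k=\ep^2\la V_{k-1},Q_k\ra$ satisfies $|\cC_k|\lesssim\ep\cE_k$ and
\begin{equation}\label{cross}
\cC_k'+\la Q_k\ra^2\lesssim B\|u\|_{k-1}+\ep^2B^2\|u\|_k^2 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{skew}, $\la V_{k+1},Q_k\ra+\la Q_{k+1},V_k\ra=0$. So \eqref{QV} and \eqref{transp} give
\[
\tfrac12\frac d{dt}\big(\la Q_k\ra^2+\ep^2\la V_k\ra^2\big)+\nu\la V_k\ra^2=\la f_k,Q_k\ra+\ep^2\la g_k,V_k\ra+O(a\,\cE_k).
\]
By Lemmas \ref{bounds} and \ref{sources} and Proposition \ref{coerc}, the right side is bounded by that of \eqref{en}.

The vorticity solves $\ep^2D_t\omega+\nu\omega=\ep^2\na u*\na u$. For $i\le k-1$ it follows that
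\[
\ep^2D_t\na^i\omega+\nu\na^i\omega=\ep^2\sum_{l\le i}\na^l(\na u)*\na^{i-l}(\na u).
\]
By \eqref{A4}, the sum has norm $\lesssim a\|u\|_k$ in $L^2(q^{\alpha+k})$. Thus $\frac{\ep^2}2\frac d{dt}\|\omega\|_{k-1}^2+\nu\|\omega\|_{k-1}^2\lesssim a\,\cE_k$. Finally, $\frac{\ep^2}2\frac d{dt}\la u\ra^2+\nu\la u\ra^2=-\la\na q,u\ra\lesssim\|u\|_k$. Adding the three estimates proves \eqref{en}.

For the cross term we use $-\la V_{k-1},V_{k+1}\ra=\la V_k\ra^2$, which gives
\[
\cC_k'+\la Q_k\ra^2=-\la V_{k-1},Q_k\ra+\ep^2\Big(\la V_k\ra^2+\la g_{k-1},Q_k\ra+\la V_{k-1},f_k\ra+O(aB\|u\|_k)\Big).
\]
Since $a\lesssim\|u\|_k$ and $B\ge1$, Lemmas \ref{bounds} and \ref{sources} imply \eqref{cross}. Lemma \ref{bounds} and Proposition \ref{coerc} also give $|\cC_k|\lesssim\ep^2B\|u\|_k\lesssim\ep\cE_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
\emph{The Darcy defect.} Since $D_t\na q=-V_2$, the field $z=u+\na q$ solves the damped transport equation
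\[
\ep^2D_tz+z=-\ep^2V_2 .
\]
For $i\le k-2$, the commutator $[D_t,\na^i]z$ is a sum of terms $\na^l(\na u)*\na^{i-1-l}(\na z)$. By \eqref{A4}, its norm in $L^2(q^{\alpha+k-2})$ is at most $C\|\na u\|_{k-3,\alpha+1}\|\na z\|_{k-3,\alpha+1}\lesssim a\zeta$. Hence $\zeta'+\ep^{-2}\zeta\lesssim a\zeta+\|u\|_k$. Under \eqref{boot} we have $a\lesssim\|u\|_k\le R/\ep$. For small $\ep$ we deduce
\begin{equation}\label{zeta}
\zeta'+\frac{\zeta}{2\ep^2}\lesssim\|u\|_k\le\frac R\ep .
\end{equation}
This proves the first part of \eqref{ap2}. Since $\zeta(0)\lesssim R/\ep$, it also gives
\begin{equation}\label{zeta1}
\int_0^{T'}\zeta\,dt\lesssim(1+T)R\,\ep .
\end{equation}

\emph{Damping of the top order norm.} Let $L\ge1$ and $\widetilde\cE=\cE_k+2L\,\cC_k$. Below, $C_L$ denotes constants that depend on $L$ but not on $R$, and $\ep$ is small in terms of $L$ and $R$. In particular $\frac12\cE_k\le\widetilde\cE\le\frac32\cE_k$.

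Add $L$ times \eqref{cross} to \eqref{en}. The terms on the right are treated as follows.
\begin{itemize}
\item We have $\ep^2a^2B\|u\|_k+L\ep^2B^2\|u\|_k^2\lesssim L\ep R^2\cD_k$, which is absorbed by $\cD_k$.
\item By \eqref{A2}, $LB\|u\|_{k-1}\le B\|u\|_k+C_LaB$. Also $B\|u\|_k\le\delta\cD_k+C_\delta\cE_k$ for any $\delta>0$.
\item Since $u=z-\na q$, we have $a\le\zeta+A$. Hence $a\,\cE_k+C_LaB\lesssim\cE_k+C_L(1+\zeta\cE_k)$.
\end{itemize}
We obtain, with a constant $C_0$ independent of $L$ and $R$,
\[
\tfrac12\widetilde\cE'+\tfrac12\cD_k+L\la Q_k\ra^2\le C_0\cE_k+C_L(1+\zeta\cE_k).
\]
Now $L\la Q_k\ra^2=L\cE_k-L-L\ep^2\cD_k$. If $L\ge4C_0$ and $L\ep^2\le\frac14$, it follows that
\begin{equation}\label{final}
\widetilde\cE'+\tfrac12\cD_k+L\widetilde\cE\le C_L(1+\zeta\widetilde\cE).
\end{equation}
By \eqref{zeta1} we may assume $C_L\int_0^{T'}\zeta\,dt\le\log2$. Gronwall's lemma gives $\widetilde\cE(t)\le2e^{-Lt}\widetilde\cE(0)+2C_L$. Taking $L=\max(1,4C_0,2\Lambda)$ and using Proposition \ref{coerc}, we obtain the first part of \eqref{ap1}. The second part follows by integrating \eqref{final}. With this bound on $\int\|u\|_k^2$, integration of the first inequality in \eqref{zeta} gives the second part of \eqref{ap2}.
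\end{proof}

\section{Proof of Theorem \ref{thm1}}

We start with the existence for fixed $\ep$. We use the following consequence of \cite[Theorems 2 and 4]{IT}, applied in all the spaces $\mathbf H^{2k}$ of that paper after replacing $q$ by $q/\ep^2$.

\begin{thm}[Ifrim--Tataru]\label{IT}
For any profile $q_0$ and any $u_0\in C^\infty(\overline{\Omega_{q_0}})$, system \eqref{sysnu} with $\nu=0$ has a regular solution on a short time interval. It can be continued as long as $q$ and $u$ stay bounded in $C^2$, $|\na q|$ stays bounded below on the boundary, and the boundary stays away from self-intersection.
\end{thm}

\begin{lem}[Local existence for fixed $\ep$]\label{local}
Fix $\ep$, $k\ge k_0$ and $R$. There is $\tau_0>0$ with the following property. If $\|q_0-b(t_0)\|_{C^2}\le\delta_0/2$ for some $t_0$, and $\|q_0\|_k+\ep\|u_0\|_k\le R$, then the smooth data $(q_0,u_0)$ launch a regular solution of \eqref{sys} on $[0,\tau_0]$. Regular solutions are determined by their data.
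\end{lem}

\begin{proof}
Constants may depend on $\ep$ in this proof, and admissibility refers to $b(t_0)$.

\emph{Approximation.} Let $\tau>0$ be a small time step. We alternate the frictionless flow of Theorem \ref{IT}, run for a time $\tau$, with the instantaneous substitution $u\mapsto e^{-\tau/\ep^2}u$. The substitution does not change $q$, and it does not increase any $\cE_l$.

Suppose that up to some time $q$ is admissible, $\|q\|_{k-1}\le\|q_0\|_{k-1}+1$ and $\cE_k\le\cE_k(0)+1$. Then $\|q\|_k$ and $\|u\|_k$ are bounded by Proposition \ref{coerc}, so $q$ and $u$ are bounded in $C^3$. The three quantities $\cE_k$, $\|q-b(t_0)\|_{C^2}$ and $\|q\|_{k-1}$ then grow at most at a rate $C(\ep,R)$. For the first this is \eqref{en}. For the second it follows by differentiating $D_tq=-\kappa q\div u$ twice. For the third, $\|D_tq\|_{k-1}\lesssim\|u\|_k$ by \eqref{A5}, and for $i\le k-1$ the commutator $[D_t,\na^i]q$ is bounded in $L^2(q^{\alpha+k-2})$ by $C\|\na u\|_{k-2,\alpha}\|\na q\|_{k-2,\alpha}$.

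The three assumptions therefore persist up to a time $\tau_0(\ep,R)$, and Theorem \ref{IT} shows that the scheme is defined until then. For $l>k$, \eqref{en} gives $\cE_l'\le C(\ep,\|q\|_{l-1},\|u\|_{l-2})\,\cE_l$. By induction on $l$, every $C^l$ norm of $(q,u)$ is bounded on $[0,\tau_0]$, uniformly in $\tau$.

\emph{Passage to the limit.} Let $X$ be the flow of the approximate velocity. The maps $X(t)$ are uniformly bi-Lipschitz. The functions $X$, $q\circ X$ and $u\circ X$ are bounded in every $C^l(\overline{\Omega_{q_0}})$. They are Lipschitz in time, except for jumps of $u\circ X$ of size $O(\tau)$ at the multiples of $\tau$. A subsequence converges in every $C^l$, uniformly in time. The limit satisfies
\[
\partial_tX=u\circ X,\qquad q\circ X=q_0(\det\na X)^{-\kappa},\qquad u\circ X=u_0-\ep^{-2}\int_0^t(u+\na q)\circ X\,ds,
\]
where the term $u$ in the integral is the limit of the sum of the jumps. This is a regular solution of \eqref{sys}.

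\emph{Uniqueness.} We use the relative energy, which was applied to the physical vacuum in \cite{LXZ}. Let $(q,u)$ and $(\tilde q,\tilde u)$ be regular solutions with the same data. Extend $\tilde q$ to $\R^d$ in the same way as $b$, extend $\tilde u$ with compact support, and extend $\rho=q^\alpha$ by zero. The residuals
\[
R_1=\partial_t\tilde q+\tilde u\cdot\na\tilde q+\kappa\tilde q\div\tilde u,\qquad R_2=\ep^2(\partial_t\tilde u+\tilde u\cdot\na\tilde u)+\tilde u+\na\tilde q
\]
are $O(\tilde q_-)$. Put $v=u-\tilde u$ and $h=\frac1\gamma\rho^\gamma+\frac1{\alpha+1}\tilde q_+^{\alpha+1}-\rho\tilde q$. By Young's inequality $h\ge\rho\tilde q_-$, and $h$ vanishes only where $\rho=\tilde q_+^\alpha$. The equations give
\[
\frac d{dt}\int\Big(\frac{\ep^2}2\rho|v|^2+h\Big)=-\int\Big(\rho|v|^2+\ep^2\rho\,v\cdot(v\cdot\na\tilde u)+\kappa h\div\tilde u+\rho v\cdot R_2+(\rho-\tilde q_+^\alpha)R_1\Big).
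\]
The integrand on the right is $O(\rho|v|^2+h)$. Gronwall's lemma shows that the two solutions coincide.
\end{proof}

For a regular solution of \eqref{sys}, the density extended by zero solves
\[
\partial_t\rho-\Delta p(\rho)=-\div(\rho z)\quad\text{in }\R^d,\qquad\div(\rho z)=\alpha q^{\alpha-1}\cS z\,\mathbf 1_{\Omega_q},
\]
and each term is integrable. Let $\tilde n$ be any nonnegative integrable solution of the porous medium equation on $[s,t]$. The $L^1$ contraction principle \cite{Va} gives
\begin{equation}\label{L1}
\|(\rho-\tilde n)(t)\|_{L^1}\le\|(\rho-\tilde n)(s)\|_{L^1}+\int_s^t\|\div(\rho z)\|_{L^1}\,dt' .
\end{equation}
If $q$ is admissible, then $\int q^{\alpha-1}\le C$ by \eqref{hardy}, and therefore
\begin{equation}\label{L1z}
\|\div(\rho z)\|_{L^1}\le C\|z\|_{C^1}\le C\zeta .
\end{equation}
Moreover $q^\alpha|q-b|\le C|q^\alpha-b_+^\alpha|$ in $\Omega_q$, as one sees by separating the cases $|q-b|\le q/2$ and $|q-b|>q/2$. With \eqref{A2} we obtain, for every $\delta>0$,
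\begin{equation}\label{interp}
\|q-b\|_{k-1}\le\delta\big(1+\|q\|_k\big)+C_\delta\|\rho-n\|_{L^1}^{1/2}.
\end{equation}

\begin{prop}\label{stab}
Let $b$ be a regular solution of \eqref{pme} on $[0,T]$ and $k\ge k_0$. There is $C_1$ such that for every $\Lambda>0$ there is $K$, and then for all $M\ge1$ and $\theta>0$ there are $\delta_1,\ep_1,C>0$, for which the following holds. Let $\ep\le\ep_1$, and let the smooth data $(q_0,u_0)$ satisfy
\[
q_0\text{ is admissible},\qquad\cN_k(0)\le M,\qquad\|\rho_0-n(0)\|_{L^1}\le\delta_1 .
\]
Then the regular solution of \eqref{sys} exists on $[0,T]$, it is admissible, it satisfies \eqref{ap1} and \eqref{ap2}, and $\sup_{[0,T]}\|q-b\|_{k-1}\le\theta$.
\end{prop}

\begin{proof}
Let $A-1$ be the supremum of $\|b(t)\|_{k-1}$ over $t\in[0,T]$ and over all admissible weights $q$. Take $C_1$ and $K$ from Proposition \ref{apriori}, and let $R=2(C_1M+K)$. By \eqref{A3} we may decrease $\theta\le\frac12$ so that $\|q-b\|_{k-1}\le\theta$ implies $\|q-b\|_{C^2}\le\delta_0/2$ for admissible $q$.

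As long as \eqref{boot} holds, \eqref{ap1} gives $\cN_k\le R/2$. Also \eqref{zeta1}, \eqref{L1} and \eqref{L1z} give $\|\rho-n\|_{L^1}\le\delta_1+C\ep$. We choose $\delta$ in \eqref{interp} with $\delta(1+R)\le\theta/2$, and then $\delta_1$ and $\ep_1$ so small that $\|q-b\|_{k-1}\le\theta$. All three conditions in \eqref{boot} are then strictly improved. At $t=0$ the improved conditions hold by \eqref{interp} alone. Lemma \ref{local} and a continuity argument extend the solution, with these bounds, to $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We apply Proposition \ref{stab} with $k=m$ and $\rho_0=n(0)$. It gives the existence, the bound \eqref{unif}, and $\int_0^T\|z\|_{C^1}\,dt\le C\eta$. Since $\theta$ is arbitrary, it also gives the convergence in $\|\cdot\|_{m-1}$.

It remains to estimate $\phi=q-b$ on $\overline{\Omega_q}$. The extension of $b$ solves the first equation in \eqref{pme} up to an error $O(b_-)$, and $b_-\le|\phi|$ on $\Omega_q$. Using $u=z-\na q$ we find
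\[
D_t\phi=\kappa q\Delta\phi+\na b\cdot\na\phi+\kappa\phi\Delta b-\kappa q\div z-z\cdot\na b+O(|\phi|).
\]
At an interior maximum of $\pm\phi$ we have $\pm(\kappa q\Delta\phi+\na b\cdot\na\phi)\le0$. The same is true at a boundary maximum. Indeed, at such a point $q=0$, the vector $\pm\na\phi$ is a nonpositive multiple of $\na q$, and $\na b\cdot\na q>0$ by \eqref{nondeg}. In Lagrangian coordinates the maximum is taken over a fixed compact set, so that almost everywhere in time
\[
\frac d{dt}\|\phi\|_{L^\infty}\le C\|\phi\|_{L^\infty}+C\|z\|_{C^1}.
\]
As $\phi(0)=0$, we obtain $\|\phi\|_{L^\infty}\le C\eta$. The bound on the distance between the boundaries follows from \eqref{haus}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We need two facts about the porous medium equation.

\begin{thm}\label{pmeasy}
\textup{(i)} \cite{Va} A solution with nonnegative integrable data converges in $L^1(\R^d)$, as $t\to\infty$, to the Barenblatt solution of the same mass.

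\textup{(ii)} \cite{LV}, see also \cite{KKV}. If $b(0)$ is a profile, then $b_\lambda(1)$ is a profile for large $\lambda$, and for every $l$ we have $\|b_\lambda(1)-b^*(1)\|_{C^l(\overline{\Omega_{b_\lambda(1)}})}\to0$ as $\lambda\to\infty$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $k=m-1\ge k_0$.

\emph{One dyadic step.} We apply Proposition \ref{stab} to the reference solution $b^*$ on the interval $[1,2]$, choosing an extension that equals the parabola $b^*$ near its support. The scaling \eqref{scale} with $\lambda=2$ turns a state at time $2$ into a state at time $1$, and it halves $\ep^2$. It maps $b^*(2)$ to $b^*(1)$ and preserves $L^1$ distances between densities. It multiplies $\cN_k$, $\zeta$ and $\|q-b^*\|_{C^2}$ by at most a fixed constant $C_2$.

We choose the parameters in the following order. First take $\Lambda$ with $C_1C_2e^{-\Lambda}\le\frac12$, which fixes $K$. Then put
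\[
M_*=\max\big(2C_2K,\ \|b^*(1)\|_k+2\big).
\]
Next take $\theta$ so small that $\|q-b^*(2)\|_{k-1}\le\theta$ makes the rescaled profile admissible at time $1$. Finally take $\delta_1$ and $\ep_1$ from Proposition \ref{stab}, with $M=M_*$.

Call a state at time $1$ \emph{good} if it is admissible, $\cN_k\le M_*$ and $\zeta\le1$. Consider a good state with $\|\rho-n^*(1)\|_{L^1}\le\delta_1$, and suppose that $\ep$ is small. It launches a solution on $[1,2]$, and by \eqref{ap2} and \eqref{L1z}
\begin{equation}\label{step}
\int_1^2\|\div(\rho z)\|_{L^1}\,dt\le C_3\ep^2 .
\end{equation}
The rescaled final state is good again. Indeed it is admissible, it satisfies $\cN_k\le C_2(C_1e^{-\Lambda}M_*+K)\le M_*$, and it satisfies $\zeta\le C\ep\le1$ by \eqref{ap2}.

\emph{Reaching a good state.} By Theorem \ref{pmeasy}, we can fix $\lambda_0\ge1$ so large that
\[
\|b_{\lambda_0}(1)-b^*(1)\|_{C^2}\le\frac{\delta_0}2,\qquad\|b_{\lambda_0}(1)\|_k\le\|b^*(1)\|_k+1,\qquad\|(b_{\lambda_0}(1))_+^\alpha-n^*(1)\|_{L^1}\le\frac{\delta_1}4 .
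\]
Here $\delta_0$ refers to $b^*$, and in the second inequality each profile serves as its own weight. Apply Theorem \ref{thm1} on $[0,\lambda_0]$. As $\ep\to0$, uniformly in $u_0$, we have $\|q(\lambda_0)-b(\lambda_0)\|_k\to0$, and $\|z(\lambda_0)\|_{m-2}\to0$ by \eqref{ap2}. In particular $\|u(\lambda_0)\|_{m-2}$ is bounded. Since $\ep\|u\|_m$ is bounded too, \eqref{A2} gives $\ep\|u(\lambda_0)\|_k\to0$. For small $\ep$, the state $(q_{\lambda_0},u_{\lambda_0})(1)$ is therefore good, and its density lies within $\delta_1/2$ of $n^*(1)$ in $L^1$.

\emph{Iteration.} Let $\lambda_j=2^j\lambda_0$. The pair $(q_{\lambda_j},u_{\lambda_j})$ solves \eqref{sys} with parameter $\ep_j^2=\ep^2/\lambda_j$. Suppose that the first $j$ steps have been performed. The state at the start of the next step is good. By \eqref{L1} and \eqref{step}, its $L^1$ distance to $n^*(1)$ is at most
\[
\frac{\delta_1}2+C_3\sum_{i<j}\ep_i^2\le\frac{\delta_1}2+2C_3\ep^2\le\delta_1 .
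\]
So the next step can be performed as well. The solution is global, and the first bound in \eqref{glob} holds. The integral in \eqref{step} is invariant under \eqref{scale}. Summing over the steps and adding the contribution of $[0,\lambda_0]$, we get
\begin{equation}\label{total}
\int_0^\infty\|\div(\rho z)\|_{L^1}\,dt\le C\eta .
\end{equation}
Together with \eqref{L1}, this proves the second bound in \eqref{glob}.

\emph{Large times.} Apply \eqref{L1} to the solution $\tilde n$ of the porous medium equation with $\tilde n(s)=\rho(s)$. It has the same mass as $n^*$, so Theorem \ref{pmeasy}(i) gives
\[
\limsup_{t\to\infty}\|\rho(t)-n^*(t)\|_{L^1}\le\int_s^\infty\|\div(\rho z)\|_{L^1}\,dt .
\]
By \eqref{total}, the right side tends to $0$ as $s\to\infty$. Then \eqref{interp} and \eqref{A3} show that $\|q_{\lambda_j}-b^*\|_{C^2}\to0$, uniformly on $[1,2]$. By \eqref{ap2}, the defect satisfies $\zeta\le C\ep_j$ throughout step $j$ for $j\ge1$. Since $u=z-\na q$ and $-\na b^*(1)=\beta x$, we obtain \eqref{asym}. The convergence of the boundary follows from \eqref{haus}.
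\end{proof}

\section{Appendix}

We first fix $\delta_0$. At each time, the flow of $\na b/|\na b|^2$ identifies a collar $\{|b|\le\delta_*\}$ with $\partial\Omega_b\times[-\delta_*,\delta_*]$, where $\delta_*$ is uniform on $[0,T]$. Let $\delta_0$ be small and let $q$ satisfy \eqref{adm}. Then $\partial\Omega_q\subset\{|b|\le\delta_0\}$, and $q$ increases along the flow lines in the collar. A flow line issued from a point of $\Omega_q$ therefore remains in $\Omega_q$ and reaches the connected set $\{b>\delta_0\}$. Hence $\Omega_q$ contains this set, and $\partial\Omega_q$ is a graph over $\partial\Omega_b$ with bounded $C^2$ norm. In particular the admissible domains are uniformly Lipschitz, they stay away from self-intersection, and
\begin{gather}
q+\na b\cdot\na q\ge c>0\quad\text{in }\overline{\Omega_q},\label{nondeg}\\
d_H(\partial\Omega_q,\partial\Omega_b)\le C\|q-b\|_{L^\infty(\Omega_q)} .\label{haus}
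\end{gather}
In the rest of the appendix $q$ is admissible and all functions are smooth on $\overline{\Omega_q}$. Implicit constants depend only on $b$ and on the indices.

\begin{lem}
For $\mu>-1$ and $\delta>0$,
\begin{gather}
\int q^\mu f^2\lesssim\int q^{\mu+2}\big(f^2+|\na f|^2\big),\label{hardy}\\
\|\na f\|_{j,\mu+1}\le\|f\|_{j+1,\mu},\qquad\|f\|_{j,\mu+1}\lesssim\|f\|_{j,\mu}\lesssim\|f\|_{j+1,\mu+1},\label{A1}\\
\|f\|_{j,\mu}\le\delta\|f\|_{j+1,\mu}+C_\delta\|f\|_{L^2(q^\alpha)}\qquad(j\ge1).\label{A2}
\end{gather}
If moreover $\mu\le\alpha+1$, then
\begin{equation}\label{A3}
\|f\|_{C^l}\lesssim\|f\|_{2l+r,\mu},\qquad\|q^{i/2}\na^if\|_{L^\infty}\lesssim\|f\|_{i+r,\mu}.
\end{equation}
\end{lem}

\begin{proof}
Multiply \eqref{nondeg} by $q^\mu f^2$, write $q^\mu\na q=\na q^{\mu+1}/(\mu+1)$ and integrate by parts. This gives $\int q^\mu f^2\lesssim\int q^{\mu+1}(f^2+|f||\na f|)$, and the Cauchy--Schwarz inequality yields Hardy's inequality \eqref{hardy}. The bounds \eqref{A1} follow. In particular $\|f\|_{j,\mu}\lesssim\|f\|_{j+1,\mu}$.

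For \eqref{A2}, the contribution of $\{q<\varrho\}$ to $\|f\|_{j,\mu}^2$ is at most $\varrho\sum_{i\le j}\int q^{\mu+j-1}|\na^if|^2\lesssim\varrho\|f\|^2_{j+1,\mu}$. We cover the rest of the domain by balls of radius $c\varrho$ on which $q\ge\varrho/2$, and use the standard interpolation inequality on each of them.

Iterating \eqref{hardy}, we find
\[
\int q^e|\na^if|^2\lesssim\|f\|^2_{N,\mu}\qquad\text{whenever } e\ge0,\quad i\le N,\quad e+N-2i\ge\mu .
\]
With $e=0$ and the embedding $H^{l+d}\subset C^l$, this gives $\|f\|_{C^l}\lesssim\|f\|_{N,\mu}$ for $N\ge2l+2d+\alpha+1$. This proves the first part of \eqref{A3}, and also the second part when $i<d$. When $i\ge d$, the Sobolev inequality on the ball of center $x$ and radius $cq(x)$ gives
\[
q(x)^i|\na^if(x)|^2\lesssim\sum_{l\le d}\int q^{i+2l-d}|\na^{i+l}f|^2\lesssim\|f\|^2_{i+r,\mu}.\qedhere
\]
\end{proof}

\begin{lem}
Let $\alpha-1\le\mu\le\alpha+1$, $i+l\le j\le N$ and $N\ge2r+3$. Then
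\begin{equation}\label{A4}
\big\||\na^if|\,|\na^lg|\big\|_{L^2(q^{\mu+j})}\lesssim\|f\|_{j,\mu}\|g\|_{N-2,\mu}+\|f\|_{j-2,\mu}\|g\|_{N,\mu}\lesssim\|f\|_{j,\mu}\|g\|_{N,\mu},
\end{equation}
where the term containing $\|f\|_{j-2,\mu}$ is absent if $j<2$. The same bounds hold for $\|fg\|_{j,\mu}$. If $k\ge k_0$, $j\le k-1$ and $\mu\in\{\alpha-1,\alpha\}$, then
\begin{equation}\label{A5}
\|qf\|_{j,\mu}\lesssim\big(1+\|q\|_{k-1}\big)\|f\|_{j,\mu+2}.
\end{equation}
\end{lem}

\begin{proof}
If $l+r\le N-2$, we bound the left side of \eqref{A4} by $\|q^{l/2}\na^lg\|_{L^\infty}\|f\|_{j-l,\mu}$. Otherwise $l\ge r+2$, so that $i+r\le j-2$, and we bound it by $\|q^{i/2}\na^if\|_{L^\infty}\|g\|_{j-i,\mu}$. In both cases \eqref{A3} concludes. The bound on $fg$ follows from the Leibniz rule.

For \eqref{A5}, the difference $\na^i(qf)-q\na^if$ is a sum of terms $\na^l(\na q)*\na^{i-1-l}f$. By \eqref{A4}, these are bounded in $L^2(q^{\mu+j})$ by $C\|\na q\|_{k-2,\mu+1}\|f\|_{j-1,\mu+1}$, and we conclude by \eqref{A1}.
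\end{proof}

For $I=(i_1,\dots,i_j)\in\{1,\dots,d\}^j$ we write $|I|=j$ and $f_I=\partial_If=\partial_{i_1}\cdots\partial_{i_j}f$. For a vector field $w$, set $h=\div w$ and
\[
\Gamma_I(w)=q\,h_I+\alpha\na q\cdot w_I+\sum_{l=1}^j\partial_{i_l}q\;h_{I\setminus i_l}.
\]
This is the part of $\partial_I(q\div w+\alpha\na q\cdot w)$ in which $q$ is differentiated at most once.

\begin{lem}\label{divcurl}
For every $j\ge0$,
\[
\|w\|_{j+1}\lesssim\sum_{|I|=j}\|\Gamma_I(w)\|_{L^2(q^{\alpha+j-1})}+\|\curl w\|_j+\|w\|_j .
\]
\end{lem}

\begin{proof}
Let $P$ denote the left side and $G$ the right side. We write $\simeq$ for equality up to an error $O(PG)$. Put $\sigma=\alpha+j$, $x_I=q\,h_I$ and $y_I=\na q\cdot w_I$, so that
\[
\div(q^\sigma w_I)=q^{\sigma-1}(x_I+\sigma y_I).
\]
Let $(\cdot,\cdot)$ be the scalar product of $L^2(q^{\sigma-1})$, summed over $|I|=j$. By \eqref{hardy}, $(x,x)+(y,y)\lesssim P^2$. Since $\sigma>0$, the integrations by parts below produce no boundary terms.

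Every vector field $v$ satisfies
\[
|\na v|^2-\tfrac12|\curl v|^2=(\div v)^2+\div(v\cdot\na v-v\div v).
\]
Take $v=w_I$, multiply by $q^{\sigma+1}$ and integrate by parts. In doing so we use $\na q\cdot(v\cdot\na v)=v\cdot\na y_I-\na^2q(v,v)$ and $-\int q^\sigma v\cdot\na y_I=\int q^{\sigma-1}(x_I+\sigma y_I)y_I$. The terms containing $\curl w$ or $\na^2q$ are $O(PG)$, and we obtain
\begin{equation}\label{boch1}
\int q^{\sigma+1}|\na^{j+1}w|^2\simeq(x,x)+2(\sigma+1)(x,y)+\sigma(\sigma+1)(y,y).
\end{equation}

Next let $j\ge1$. Since $x_I+\sigma y_I$ is symmetric in $I$, we have, with summation over $i,l$ and $|J|=j-1$,
\[
(\Gamma-x-\alpha y,\;x+\sigma y)=j\int\partial_iq\,h_J\div(q^\sigma\partial_iw_J)\simeq-j\int q^\sigma\,\partial_lh_J\;\partial_iq\;\partial_i(w_l)_J .
\]
Replacing $\partial_iw_l$ by $\partial_lw_i$ in the last integral costs at most
\[
C\|\na^{j+1}w\|_{L^2(q^{\sigma+1})}\|\na^{j-1}\curl w\|_{L^2(q^{\sigma-1})},
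\]
which is $O(PG)$ by \eqref{hardy}. After this replacement the right side equals $-j(x,y)$. For $j=0$ we simply have $\Gamma=x+\alpha y$. In all cases, therefore,
\[
(\Gamma,x+\sigma y)\simeq(x+\alpha y,x+\sigma y)-j(x,y)=(x,x)+2\alpha(x,y)+\alpha\sigma(y,y).
\]
Comparing with \eqref{boch1}, we arrive at
\[
(\Gamma,x+\sigma y)\simeq\frac{\alpha}{\sigma+1}\int q^{\sigma+1}|\na^{j+1}w|^2+\frac{j+1}{\sigma+1}\,(x,x).
\]
The left side is $O(PG)$, and both terms on the right are nonnegative. The derivatives of order at most $j$ contribute $O(\|w\|_j^2)=O(PG)$ to $P^2$. Hence $P^2\lesssim PG$.
\end{proof}

\end{document}
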